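# From brittle damage to plasticity for arbitrary convex laws, via a vanishing mass inequality of any order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babadjian, Iurlano and Rindler derived Hencky plasticity as a Γ-limit of brittle damage for isotropic quadratic energies in dimensions two and three. We identify the Γ-limit in every dimension for general convex energies, with no isotropy, homogeneity, smoothness or upper growth assumption. We also treat Dirichlet conditions and the rescaled regime left open in their work, and we determine which yield sets arise. The lower bound rests on a quantitative inequality for concentrations of fields satisfying a linear differential constraint of any order. This inequality also proves the $L^1$ Vanishing Mass Conjecture for operators of any order. Gennaioli and Rindler recently proved it for first-order operators.

## 1. Introduction

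Throughout, $n\ge2$ and $\Omega\subset\mathbb R^n$ is a bounded Lipschitz open set with outer normal $\nu$. We write $\mathbb M$ for the symmetric $n\times n$ matrices, $a\odot b=\frac12(a\otimes b+b\otimes a)$, and
$$\Lambda=\{a\odot b:\ a,b\in\mathbb R^n\}.$$
The space $BD(\Omega)$ consists of the $u\in L^1(\Omega;\mathbb R^n)$ whose symmetric gradient is a finite measure $Eu=e(u)\,dx+E^su$. The subspace where $E^su=0$ is $LD(\Omega)$. *Sublinear* means finite, convex and positively 1-homogeneous. For sublinear $H$ and a vector measure $p$, we write $H(p)$ for the measure $H(dp/d|p|)\,|p|$.

### 1.1 Previous results

The rescaled Francfort–Marigo energy [FM] of a displacement $u\in H^1(\Omega;\mathbb R^n)$ and a damaged set with characteristic function $\chi$ is
$$F_\varepsilon(u,\chi)=\frac12\int_\Omega\big[\eta_\varepsilon\chi\mathbf A_w+(1-\chi)\mathbf A_s\big]e(u):e(u)\,dx+\frac\kappa\varepsilon\int_\Omega\chi\,dx .$$
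Suppose that $\eta_\varepsilon/\varepsilon\to\alpha\in(0,\infty)$, that $n\in\{2,3\}$, and that both tensors are isotropic with positive Lamé coefficients. Babadjian, Iurlano and Rindler [BIR1, Theorem 3.1] proved that $F_\varepsilon$ then Γ-converges to a Hencky plasticity functional. Its density is the infimal convolution of $\frac12\mathbf A_s\xi:\xi$ and $\sqrt{2\alpha\kappa h}$, where, in terms of the eigenvalues of $\xi$,
$$h(\xi)=\mu_w\Big(\sum_i|\xi_i|\Big)^2+(\lambda_w+\mu_w)\Big(\sum_i\xi_i\Big)^2.\tag{1.1}$$
For $\eta_\varepsilon\ll\varepsilon$ they proposed the rescaling $\sqrt{\varepsilon/\eta_\varepsilon}\,F_\varepsilon$ and left its limit open.

To my knowledge, this remains the most general result on the Hencky limit of $F_\varepsilon$. Bonhomme has studied quasistatic evolutions [Bo1] and a two-dimensional finite element version [Bo2]. The Hencky limit in [Bo2] is again stated for an isotropic weak phase.

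There have been two recent advances on neighbouring problems.

* The dual problem of optimal light structures was solved for the squared Frobenius norm and $n\le3$ in [BIR2]. Andreakis, Iurlano and Rindler [AIR] extended this to all *quadratic* laws and all dimensions. Their lower bound uses Tartar's compensated compactness theorem for quadratic forms.
* Gennaioli and Rindler [GR] proved the $L^1$ form of Bouchitté's Vanishing Mass Conjecture [Bou] for *first-order* constant-coefficient operators. See [DGPR, FT] for further first-order results, and [AA, S] for related work on $\mathcal A$-free Young measures.

Neither advance covers non-quadratic damage. The compatibility condition for $e(u)$ has order two. One cannot simply work with $\nabla u$ instead, since Korn's inequality fails in $L^1$ [O].

### 1.2 The main theorem

We assume the following.

* **(F)** $f:\mathbb M\to[0,\infty)$ is convex, vanishes exactly at $0$, and $f(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$.
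* **(G)** $g:\mathbb M\to\mathbb R$ is convex and $g(\xi)\ge c_0(1+|\xi|)$ for some $c_0>0$.

Let $0<\beta_\varepsilon\to\beta\in(0,\infty]$, where $\varepsilon\to0$ along any sequence. Fix any class $X$ with $W^{1,\infty}(\Omega;\mathbb R^n)\subset X\subset LD(\Omega)$, for example $X=H^1$. For $u\in X$ and measurable $\chi:\Omega\to\{0,1\}$ put
$$E_\varepsilon(u,\chi)=\int_\Omega(1-\chi)\,\beta_\varepsilon f(e(u))+\frac\chi\varepsilon\,g(\varepsilon e(u))\,dx .$$
Set $E_\varepsilon=+\infty$ elsewhere on $L^1(\Omega;\mathbb R^n)\times L^1(\Omega)$.

Let $f_\beta=\beta f$ if $\beta<\infty$. Let $f_\infty$ be $0$ at the origin and $+\infty$ elsewhere. Define
$$K=\{\tau\in\mathbb M:\ \tau:\xi\le g(\xi)\text{ for all }\xi\in\Lambda\},\tag{1.2}$$
$$H(\xi)=\sup_{\tau\in K}\tau:\xi,\qquad W(\xi)=\inf_{\zeta\in\mathbb M}\{f_\beta(\zeta)+H(\xi-\zeta)\}.$$

**Theorem A.** *Assume (F) and (G).*

1. *The functionals $E_\varepsilon$ Γ-converge in $L^1(\Omega;\mathbb R^n)\times L^1(\Omega)$ to*
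$$E_0(u,\chi)=\begin{cases}\displaystyle\int_\Omega W(e(u))\,dx+\int_\Omega H(E^su)&\text{if }u\in BD(\Omega),\ \chi=0,\\ +\infty&\text{otherwise.}\end{cases}$$
2. *Let $u_0\in W^{1,\infty}(\mathbb R^n;\mathbb R^n)$, and add to $E_\varepsilon$ the constraint $u=u_0$ on $\partial\Omega$. The Γ-limit is then*
$$E_0(u,\chi)+\int_{\partial\Omega}H\big((u_0-u)\odot\nu\big)\,d\mathcal H^{n-1}.$$
*In this case the infima converge, and almost minimizers converge along subsequences to minimizers of the limit.*

In particular, the limit depends only on the values of $g$ on $\Lambda$.

To specialize to $F_\varepsilon$, define for $|b|=1$ the symmetric acoustic tensor $\mathsf A(b)$ by $\mathsf A(b)a\cdot a=\mathbf A_w(a\odot b):(a\odot b)$. Let $H_\alpha$ be the support function of
$$K_\alpha=\{\tau\in\mathbb M:\ \mathsf A(b)^{-1}\tau b\cdot\tau b\le2\alpha\kappa\text{ for all }|b|=1\}.$$

**Corollary 1.1.** *Let $n\ge2$, and let $\mathbf A_w,\mathbf A_s$ be arbitrary symmetric positive definite tensors.*

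1. *If $\eta_\varepsilon/\varepsilon\to\alpha\in(0,\infty)$, then $F_\varepsilon$ Γ-converges to $E_0$ with $f_\beta(\xi)=\frac12\mathbf A_s\xi:\xi$ and $K=K_\alpha$.*
2. *If $\eta_\varepsilon/\varepsilon\to0$, then $\sqrt{\varepsilon/\eta_\varepsilon}\,F_\varepsilon$ Γ-converges to the rigid-plastic functional equal to $\int_\Omega H_1(Eu)$ on $BD(\Omega)\times\{0\}$ and to $+\infty$ elsewhere.*
3. *If $\mathbf A_w$ is isotropic with $\lambda_w,\mu_w>0$, then $H_\alpha=\sqrt{2\alpha\kappa h}$, with $h$ as in (1.1).*

### 1.3 The concentration inequality

Let $\mathcal A=\sum_{|I|=\ell}A_I\partial^I$ have order $\ell\ge1$, where the $A_I$ are linear maps between finite-dimensional Euclidean spaces $V$ and $V'$. Its symbol and wave cone are
$$\mathbb A(k)=\sum_{|I|=\ell}A_Ik^I,\qquad\Lambda_{\mathcal A}=\bigcup_{|k|=1}\ker\mathbb A(k).$$
The cone $\Lambda_{\mathcal A}$ is closed. No rank condition is imposed. Following [GR], a *barrier* is a sublinear function $\Phi:V\to\mathbb R$ with $\Phi\ge0$ on $\Lambda_{\mathcal A}$.

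**Theorem B.** *For each $\delta\in(0,1)$ there is a constant $C_\delta$, depending only on $\mathcal A$ and $\delta$, with the following property. Let $\Phi$ be a 1-Lipschitz barrier and let $\gamma>0$. Let $\psi\in C^2([0,\infty))$ vanish near $0$ and satisfy*
$$0\le\psi'\le1,\qquad0\le s\psi''(s)\le\gamma .$$
*Then every $z\in L^1(\mathbb R^n;V)$ with $\mathcal Az=0$ satisfies*
$$\int_{\mathbb R^n}\frac{\psi(|z|)}{|z|}\,\Phi(z)\,dx\ \ge\ -\big(2\delta+C_\delta\gamma+\sqrt{2\gamma}\big)\|z\|_{L^1}.\tag{1.3}$$

The factor $\psi(|z|)/|z|$ is a slowly varying cut-off that selects the large values of $z$. Theorem B gives the following statement, whose first-order case is due to [GR].

**Theorem C.** *Let $U\subset\mathbb R^n$ be bounded and open, and let $\Sigma$ be the unit sphere of $V$. Let $v_j\in L^1(U;V)$ satisfy $\mathcal Av_j=0$ in $U$, $\|v_j\|_{L^1}=1$, and $v_j\to0$ in measure. Assume that $v_j\,dx\overset*\rightharpoonup v$ as measures on $\overline U$, with $|v|(\partial U)=0$.*

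*Then every weak-star limit $\mu$ of $(v_j/|v_j|)_\#(|v_j|\,dx)$ has the form $\mu=\int\sigma\,d\pi(\sigma)$. Here $\pi$ is a probability measure on the set of probability measures on $\Sigma$ whose barycentre lies in $\Lambda_{\mathcal A}$.*

**Origin of the ideas.** Barriers and smoothing by a semigroup are used in [GR], and Fisher information estimates in [DGPR]. Both papers use the heat flow and first-order constraints. Inverting the symbol at a frozen vector outside the wave cone is an idea of De Philippis and Rindler [DPR].

The new step is Lemma 2.2, which uses the Poisson kernel. This kernel decays slowly enough to dominate pointwise any smooth zero-order multiplier applied to its own gradient. The vector can therefore be frozen separately at every point and scale, and the order of $\mathcal A$ plays no role.

## 2. Proof of Theorem B

Assume $z\not\equiv0$. Let $P_t(x)=c_nt(t^2+|x|^2)^{-(n+1)/2}$ be the Poisson kernel, so that $\widehat{P_t}(k)=e^{-t|k|}$. On $\mathbb R^n\times(0,\infty)$ define
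$$\rho=P_t*|z|>0,\qquad m=P_t*z,\qquad w=m/\rho .$$
Then $|w|\le1$ and $\int\rho(x,t)\,dx=\|z\|_1$. In this section $\nabla$ and $\Delta$ act on all $n+1$ variables, $\partial_0=\partial_t$, and $\iint$ denotes integration over the half-space in $dx\,dt$.

Since $|\nabla^lP_t|\le Ct^{-l}P_t$, we have
$$|\nabla^l\rho|+|\nabla^lm|\le Ct^{-l}\rho,\qquad|\nabla^lw|\le Ct^{-l}\qquad(l=1,2).\tag{2.1}$$

We first record a form of the classical Littlewood–Paley identity.

**Lemma 2.1.** *Let $\omega\in C^2([0,\infty))$ satisfy $\omega(0)=0$, with $\omega'$ and $s\omega''(s)$ bounded. Let $F\in C^2(V)$, and put $Y=\omega(\rho)F(w)$ and $J(t)=\int Y(x,t)\,dx$. Then*
$$\begin{aligned}\Delta Y={}&\omega''(\rho)|\nabla\rho|^2F(w)+2\Big(\omega'(\rho)-\frac{\omega(\rho)}\rho\Big)\nabla\rho\cdot\nabla[F(w)]\\&+\omega(\rho)\sum_{i=0}^nD^2F(w)[\partial_iw,\partial_iw].\end{aligned}\tag{2.2}$$
*Moreover, there are $s_j\to0$ and $T_j\to\infty$ such that*
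$$\int_{s_j}^{T_j}\!\!\int t\,\Delta Y\,dx\,dt=\int\omega(|z|)F(z/|z|)\,dx-J(T_j)+o(1).\tag{2.3}$$
*The integrand on the right is understood to be $0$ where $z=0$.*

*Proof.* Both $\rho$ and $\rho w$ are harmonic, so $\rho\Delta w=-2\sum_i\partial_i\rho\,\partial_iw$. The chain rule gives (2.2).

By (2.1), $|\nabla^lY|\le Ct^{-l}\rho$ for $l=0,1,2$. Hence $J$ is bounded and $C^2$. The spatial derivatives integrate to zero, so $J''=\int\Delta Y\,dx$.

The map $(\rho,m)\mapsto\omega(\rho)F(m/\rho)$ is Lipschitz on the cone $\{|m|\le\rho\}$. Also $(\rho,m)\to(|z|,z)$ in $L^1$ as $t\to0$. Thus $J(0+)=\int\omega(|z|)F(z/|z|)\,dx$.

Because $J$ is bounded, $\liminf|tJ'(t)|=0$ both as $t\to0$ and as $t\to\infty$. Now (2.3) follows from $\int_s^TtJ''\,dt=[tJ'-J]_s^T$. ∎

Taking $\omega(s)=s$ and $F(w)=|w|^2$, and using $J\ge0$, we obtain
$$\iint t\rho|\nabla w|^2\le\tfrac12\|z\|_1 .\tag{2.4}$$
Taking $F=1$, we obtain for every convex $\omega$ as in the lemma with $0\le\omega'\le1$
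$$\iint t\,\omega''(\rho)|\nabla\rho|^2\le\|z\|_1 .\tag{2.5}$$

The equation $\mathcal Az=0$ is used only in the next lemma.

**Lemma 2.2.** *If $B\subset V\setminus\Lambda_{\mathcal A}$ is compact, then*
$$\iint_{\{w\in B\}}t\,\frac{|\nabla\rho|^2}\rho\le C(\mathcal A,B)\,\|z\|_1 .$$

*Proof.* **Step 1: a kernel bound.** For $c\in B$ and $k\ne0$ put
$$s_c(k)=\frac{\mathbb A(k)^T\mathbb A(k)c}{|\mathbb A(k)c|^2}\in V .$$
The denominator is bounded below for $c\in B$ and $|k|=1$. So $s_c$ is smooth and 0-homogeneous, and its derivatives on the sphere are bounded uniformly in $c\in B$. Since $\mathbb A(k)\hat z(k)=0$,
$$s_c(k)\cdot c=1,\qquad s_c(k)\cdot\hat z(k)=0.\tag{2.6}$$

Let $d_0(k)=-|k|$ and $d_i(k)=\mathrm ik_i$ for $1\le i\le n$. Define kernels $N^{c,i}_t=t^{-n}N_1^{c,i}(\cdot/t)$ by
$$\widehat{N^{c,i}_t}(k)=t\,d_i(k)\,e^{-t|k|}s_c(k).$$
We claim that
$$|N_t^{c,i}|\le CP_t\qquad\text{uniformly in }c\in B.\tag{2.7}$$
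By scaling we may take $t=1$. We have $|\partial^I\widehat{N_1^{c,i}}(k)|\le C_I|k|^{1-|I|}e^{-|k|/2}$. Decompose this symbol by a smooth dyadic partition of unity. Integration by parts shows that the piece supported in $2^{l-1}\le|k|\le2^{l+1}$ has inverse Fourier transform bounded by
$$C\,2^{l(n+1)}e^{-2^l/4}(1+2^l|x|)^{-n-2}.$$
The sum over $l\in\mathbb Z$ is at most $C\min(1,|x|^{-n-1})\le CP_1(x)$. This proves (2.7).

**Step 2: a pointwise estimate.** For every $c\in B$, $x\in\mathbb R^n$ and $t>0$,
$$t\,(\partial_i\rho)(x,2t)=\int N_t^{c,i}(x-y)\cdot\big(\rho(y,t)c-m(y,t)\big)\,dy .\tag{2.8}$$
Indeed, both sides are continuous and integrable in $x$. By (2.6), both have Fourier transform $t\,d_i(k)e^{-2t|k|}\widehat{|z|}(k)$.

Fix $(x,t)$ with $w(x,2t)\in B$, and use (2.8) with $c=w(x,2t)$. The semigroup property gives
$$\int P_t(x-y)\rho(y,t)\,dy=\rho(x,2t),\qquad\int P_t(x-y)m(y,t)\,dy=\rho(x,2t)\,c .$$
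Put $Q_t=\rho(\cdot,t)|w(\cdot,t)|^2$. By (2.7), the Cauchy–Schwarz inequality, and expansion of the square,
$$\begin{aligned}t^2\frac{|\nabla\rho|^2}\rho(x,2t)&\le C\int P_t(x-y)\rho(y,t)|w(y,t)-c|^2\,dy\\&=C\,(P_t*Q_t-Q_{2t})(x).\end{aligned}\tag{2.9}$$
The equality in (2.9) holds whether or not $w(x,2t)\in B$. In particular, $P_t*Q_t-Q_{2t}\ge0$ everywhere.

**Step 3: telescoping.** Let $\mathcal Q(t)=\int Q_t\,dx\in[0,\|z\|_1]$. For $0<s<T$,
$$\int_s^T\!\!\int(P_t*Q_t-Q_{2t})\,dx\,\frac{dt}t=\int_s^{2s}\mathcal Q\,\frac{dt}t-\int_T^{2T}\mathcal Q\,\frac{dt}t\le\|z\|_1\log2 .$$
Integrate (2.9) against $dx\,dt/t$ over $\{w(x,2t)\in B\}$, and change variables from $2t$ to $t$. ∎

*Proof of Theorem B.* Let $F$ be the convolution of $\Phi$ with an even smooth probability density supported in the ball of radius $\delta$. Then $F$ is smooth, convex and 1-Lipschitz, and $\Phi\le F\le\Phi+\delta$. Put
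$$B=\{c\in V:\ |c|\le1,\ \operatorname{dist}(c,\Lambda_{\mathcal A})\ge\delta\}.$$
Since $\Phi\ge-\operatorname{dist}(\cdot,\Lambda_{\mathcal A})$ and $0\in\Lambda_{\mathcal A}$, we have $F(w)\ge-\delta-\mathbf 1_B(w)$. Also
$$q(s):=\psi'(s)-\frac{\psi(s)}s=\frac1s\int_0^sr\psi''(r)\,dr\in[0,\gamma].$$

Apply (2.2) with $\omega=\psi$. Its last term is nonnegative, so
$$\Delta Y\ge-\delta\,\psi''(\rho)|\nabla\rho|^2-\gamma\,\mathbf 1_B(w)\frac{|\nabla\rho|^2}\rho-2q(\rho)|\nabla\rho||\nabla w| .$$
We integrate the three terms against $t\,dx\,dt$. In absolute value, the first contributes at most $\delta\|z\|_1$ by (2.5). The second contributes at most $C_\delta\gamma\|z\|_1$ by Lemma 2.2.

For the third, apply (2.5) to $\omega(s)=\int_0^s\psi(r)\,dr/r$. This function satisfies $0\le\omega'\le1$ and $\omega''(s)=q(s)/s$. Together with (2.4), this gives
$$2\iint tq(\rho)|\nabla\rho||\nabla w|\le2\Big(\gamma\iint t\frac{q(\rho)}\rho|\nabla\rho|^2\Big)^{1/2}\Big(\iint t\rho|\nabla w|^2\Big)^{1/2}\le\sqrt{2\gamma}\,\|z\|_1 .$$

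For $Y=\psi(\rho)F(w)$ we have $J(T)=0$ for large $T$, because $\rho(\cdot,T)\le CT^{-n}\|z\|_1$ and $\psi$ vanishes near $0$. Hence (2.3) yields
$$\int\psi(|z|)F(z/|z|)\,dx\ge-\big(\delta+C_\delta\gamma+\sqrt{2\gamma}\big)\|z\|_1 .$$
Since $F\le\Phi+\delta$ and $0\le\psi(s)\le s$, inequality (1.3) follows. ∎

## 3. Concentrating sequences

Call a sequence $(r_j)$ *equi-integrable* if it is bounded in $L^1$ and
$$\sup_j\int(|r_j|-a)_+\,dx\to0\quad\text{as }a\to\infty.$$

**Proposition 3.1.** *Let $z_j=y_j+r_j$ satisfy $\mathcal Az_j=0$ in $\mathbb R^n$. Assume that $(y_j)$ is bounded in $L^1$, that $\int\min(|y_j|,1)\,dx\to0$, and that $(r_j)$ is equi-integrable. Then, for every barrier $\Phi$,*
$$\liminf_{j\to\infty}\int\Phi(y_j)\,dx\ge0 .$$

*Proof.* We may assume that $\Phi$ is 1-Lipschitz. Fix $a,\gamma>0$. Since $\int_a^\infty ds/s=\infty$, we can choose $\psi$ as in Theorem B with $\psi=0$ on $[0,a]$ and $\psi'(s)=1$ for all large $s$. Then $0\le s-\psi(s)\le C_\psi$.

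Put $\Psi(z)=\psi(|z|)\Phi(z)/|z|$. This function vanishes for $|z|\le a$ and satisfies $|\Psi-\Phi|\le C_\psi$. It is 2-Lipschitz, because $\psi(s)/s$ and $s(\psi(s)/s)'$ both lie in $[0,1]$.

Write $r_j=r_j'+r_j''$ with $|r_j'|\le a$ and $|r_j''|=(|r_j|-a)_+$. Since $\Psi(r_j')=0$,
$$|\Psi(z_j)-\Phi(y_j)|\le2|r_j''|+|\Psi(y_j+r_j')-\Phi(y_j)|\le2|r_j''|+\min(3|y_j|,\,C_\psi+a).$$
The integral of the last term tends to $0$. Theorem B therefore gives
$$\liminf_j\int\Phi(y_j)\ge-\big(2\delta+C_\delta\gamma+\sqrt{2\gamma}\big)\sup_j\|z_j\|_1-2\sup_j\int(|r_j|-a)_+ .$$
Let $a\to\infty$, then $\gamma\to0$, then $\delta\to0$. ∎

The proof of Theorem A uses only Proposition 3.1 from this section.

*Proof of Theorem C.* **Step 1: localization.** Let $\Phi$ be a barrier and $\varphi\in C_c^\infty(U;[0,1])$. By Leibniz's rule,
$$\mathcal A(\varphi v_j)=\sum_{|I|<\ell}\partial^Ih_{j,I},\qquad h_{j,I}\text{ bounded in }L^1(\mathbb R^n).$$
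Let $G$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^n$, and recall that $G,\nabla G\in L^1$. The operator
$$Rh=h-G*h=-\sum_{i=1}^n\partial_i(\partial_iG*h)$$
is bounded on $L^1$ and commutes with derivatives.

The convolution of a fixed $L^1$ kernel with an $L^1$-bounded sequence is equi-integrable. To see this, split the kernel into a bounded part and a part of small $L^1$ norm. The first expression for $R$ therefore gives
$$z_j:=R^\ell(\varphi v_j)=\varphi v_j+r_j,\qquad(r_j)\text{ equi-integrable}.$$
In $\partial^IR^\ell h_{j,I}$, use the second expression for exactly $\ell-|I|\ge1$ of the factors $R$. This gives
$$\mathcal Az_j=\sum_{|I|=\ell}\partial^Ib_{j,I},\qquad b_j=(b_{j,I})_I\text{ equi-integrable}.$$

Thus $(z_j,b_j)$ is annihilated by the homogeneous operator $\tilde{\mathcal A}(z,b)=\mathcal Az-\sum_{|I|=\ell}\partial^Ib_I$. Note that $(z,0)\in\Lambda_{\tilde{\mathcal A}}$ if and only if $z\in\Lambda_{\mathcal A}$.

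Fix $\delta>0$. The unit vectors $(z,b)\in\Lambda_{\tilde{\mathcal A}}$ with $\Phi(z)+\delta|z|\le0$ form a compact set on which $b\ne0$. So $\Phi(z)+\delta|z|+C|b|$ is a barrier for $\tilde{\mathcal A}$ when $C$ is large. Proposition 3.1 with $y_j=(\varphi v_j,0)$ gives $\liminf_j\int\varphi\Phi(v_j)\ge-\delta$. Since $\delta$ is arbitrary,
$$\liminf_j\int\varphi\,\Phi(v_j)\,dx\ge0 .$$

By sublinearity,
$$\int_U(1-\varphi)\Phi(v_j)\,dx\ge\Phi\Big(\int_U(1-\varphi)v_j\,dx\Big)\longrightarrow\Phi\Big(\int_{\overline U}(1-\varphi)\,dv\Big).$$
The last quantity tends to $0$ as $\varphi\uparrow\mathbf 1_U$. We conclude that $\int_\Sigma\Phi\,d\mu\ge0$ for every barrier.

**Step 2: separation.** This step follows [GR, Section 2]. Let $\mathcal W$ be the weak-star compact set of probability measures on $\Sigma$ with barycentre in $\Lambda_{\mathcal A}$. The mixtures $\int_{\mathcal W}\sigma\,d\pi(\sigma)$ form a convex weak-star compact set.

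If $\mu$ is not in this set, there is $\phi\in C(\Sigma)$ with $\int\phi\,d\mu<0\le\int\phi\,d\sigma$ for all $\sigma\in\mathcal W$. Define, using finite sums,
$$\Phi(z)=\inf\Big\{\sum_it_i\phi(c_i):\ t_i\ge0,\ c_i\in\Sigma,\ \sum_it_ic_i=z\Big\}.$$
This function is less than $+\infty$, subadditive and positively homogeneous. It is nonnegative on $\Lambda_{\mathcal A}$ by the choice of $\phi$. In particular $\Phi(0)=0$, so $\Phi$ is finite and is a barrier. But $\Phi\le\phi$ on $\Sigma$, which contradicts Step 1. ∎

## 4. Theorem A: compactness and lower bound

We use the following standard facts about $BD$ on Lipschitz sets [T, Ba]. The embedding $BD(\Omega)\subset L^1$ is compact. Every $v\in BD(\Omega)$ has a trace in $L^1(\partial\Omega)$, and its extension by zero satisfies
$$E(v\mathbf 1_\Omega)=Ev|_\Omega-v\odot\nu\;\mathcal H^{n-1}|_{\partial\Omega}.\tag{4.1}$$

**Lemma 4.1.** *The set $K$ is a compact convex neighbourhood of $0$, and*
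$$H(p)=\inf\Big\{\sum_{i=1}^N\theta_ig(\xi_i):\ N\in\mathbb N,\ \theta_i\ge0,\ \xi_i\in\Lambda,\ \sum_{i=1}^N\theta_i\xi_i=p\Big\}.\tag{4.2}$$
*Moreover $0\le W\le H$ and $W(\xi+p)\le W(\xi)+H(p)$. In particular, $W$ is Lipschitz.*

*Proof.* The right side of (4.2) is finite, since $\Lambda=-\Lambda$ spans $\mathbb M$. It is at least $c_0|p|$, and it is sublinear. A linear function $p\mapsto\tau:p$ lies below it exactly when $\tau\in K$. It is therefore the support function of $K$, and $K$ has the stated properties. The assertions about $W$ follow from $f_\beta(0)=0$ and the subadditivity of $H$. ∎

**Proposition 4.2.** *Let $U$ be bounded and open, and let $\varepsilon_j\to0$. Let $u_j\in LD(U)$ converge in $L^1(U)$, and let $\chi_j$ be characteristic functions. Put*
$$\zeta_j=(1-\chi_j)e(u_j),\qquad p_j=\chi_je(u_j),\qquad D_j=\frac{\chi_j}{\varepsilon_j}\,g(\varepsilon_je(u_j)).$$
*Assume that $(\zeta_j)$ is equi-integrable and $(D_j)$ is bounded in $L^1$. If $p_j\overset*\rightharpoonup p$ and $D_j\overset*\rightharpoonup D$ as measures on $U$, then $H(p)\le D$.*

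*Proof.* **Step 1: the constraint.** On $V=\mathbb R\times\mathbb M$ consider the Saint-Venant operator acting on the second component. Its symbol is
$$\mathbb A(k)(\theta,\xi)=2(\xi k)\odot k-(\operatorname{tr}\xi)\,k\otimes k-|k|^2\xi .$$
If $k\neq0$ and this vanishes, then $\xi$ has the form $a\odot k$. Conversely, substitution shows that it vanishes for every $\xi=a\odot k$. Hence $\Lambda_{\mathcal A}=\mathbb R\times\Lambda$. By the Fourier transform, $\mathcal A(\theta,e(v))=0$ for all $\theta\in L^1(\mathbb R^n)$ and $v\in LD(\mathbb R^n)$.

**Step 2: a barrier.** Fix $\tau\in K$ and $0<r<1$, and put $\tilde g(\xi)=g(\xi)-r\tau:\xi$. This function is convex, and $\tilde g(\xi)\ge(1-r)c_0(1+|\xi|)$ for $\xi\in\Lambda$. Let $\mathcal G$ be the set of pairs $(s,\sigma)\in V$ such that $s+\sigma:\xi\le\tilde g(\xi)$ for all $\xi\in\mathbb M$.

For each nonzero $(\theta,\xi)\in\mathbb R\times\Lambda$ there is $(s,\sigma)\in\mathcal G$ with $s\theta+\sigma:\xi>0$:

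* If $\theta>0$, take an affine function supporting $\tilde g$ at $\xi/\theta$.
* If $\theta<0$, take any element of $\mathcal G$ and decrease $s$ sufficiently.
* If $\theta=0$, choose $t>0$ with $\tilde g(t\xi)>\tilde g(0)$, and take an affine function supporting $\tilde g$ at $t\xi$.

The unit sphere of $\mathbb R\times\Lambda$ is compact. So there is a finite set $\mathcal G_0\subset\mathcal G$ for which
$$\Phi(\theta,\xi)=\max_{(s,\sigma)\in\mathcal G_0}(s\theta+\sigma:\xi)$$
is a barrier. It satisfies $\Phi(\theta,\xi)\le\theta\tilde g(\xi/\theta)$ for all $\theta>0$ and $\xi\in\mathbb M$. With $\theta_j=\chi_j/\varepsilon_j$, it follows that
$$\Phi(\theta_j,p_j)\le D_j-r\tau:p_j\qquad\text{a.e. in }U.\tag{4.3}$$
Where $\chi_j=0$, both sides of (4.3) vanish.

**Step 3: conclusion.** Let $0\le\varphi\in C_c^\infty(U)$, and write
$$\big(\varphi\theta_j,\,e(\varphi u_j)\big)=y_j+r_j,\qquad y_j=\varphi\,(\theta_j,p_j),\quad r_j=(0,\ \varphi\zeta_j+u_j\odot\nabla\varphi).$$
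The left side is $\mathcal A$-free on $\mathbb R^n$, and $(r_j)$ is equi-integrable. By (G), $c_0(\theta_j+|p_j|)\le D_j$. So $(y_j)$ is bounded in $L^1$, and $y_j$ vanishes outside a set of measure $O(\varepsilon_j)$.

Proposition 3.1 and (4.3) give
$$\int\varphi\,dD\ge r\int\varphi\,\tau:dp .$$
Letting $r\to1$, we get $D\ge\tau:p$ as measures. Pass to densities with respect to $D+|p|$, and take the supremum over a countable dense set of $\tau\in K$. ∎

**Lower bound in part 1.** Let $(u_j,\chi_j)\to(u,\chi)$ in $L^1\times L^1$. Passing to a subsequence, we may assume that $E_{\varepsilon_j}(u_j,\chi_j)$ is bounded and converges to its lower limit. In the notation of Proposition 4.2,
$$E_{\varepsilon_j}(u_j,\chi_j)=\beta_{\varepsilon_j}\int_\Omega f(\zeta_j)\,dx+\int_\Omega D_j\,dx .$$
By (F), the sequence $(\zeta_j)$ is equi-integrable. By (G), $\|\chi_j\|_1\le C\varepsilon_j$ and $\|p_j\|_1\le C$.

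Along a further subsequence, $\zeta_j\rightharpoonup\zeta$ in $L^1$, $p_j\overset*\rightharpoonup p$ and $D_j\overset*\rightharpoonup D$. Hence $\chi=0$, $u\in BD(\Omega)$ and $Eu=\zeta\,dx+p$.

Convexity gives $\int f(\zeta)\le\liminf\int f(\zeta_j)$. If $\beta=\infty$, this forces $\zeta=0$. For every $\beta$, Proposition 4.2 now yields
$$\lim_jE_{\varepsilon_j}(u_j,\chi_j)\ge\int_\Omega f_\beta(\zeta)\,dx+\int_\Omega H(p)\ge E_0(u,0).$$
The last inequality holds because $p=(e(u)-\zeta)\,dx+E^su$.

**Lower bound in part 2.** Take a ball $U\supset\overline\Omega$, and extend $u_j$ by $u_0$ and $\chi_j$ by $0$. By (4.1), the extensions lie in $LD(U)$, and Proposition 4.2 applies on $U$. Again by (4.1), the limit $p$ equals $(u_0-u)\odot\nu\,\mathcal H^{n-1}$ on $\partial\Omega$. The same argument, with $\int_{\overline\Omega}H(p)$ in place of $\int_\Omega H(p)$, gives the boundary term.

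**Compactness in part 2.** We have seen that bounded energy implies $\chi_j\to0$ and $\|e(u_j)\|_1\le C$. The zero extension $v$ of $u_j-u_0$ lies in $LD(\mathbb R^n)$ and is supported in $\overline\Omega$. Its components therefore satisfy $\|v^i\|_1\le C\|\partial_iv^i\|_1\le C\|e(v)\|_1$. So $(u_j)$ is bounded in $BD(\Omega)$ and precompact in $L^1$. The statements about infima and minimizers follow from this and the Γ-convergence.

## 5. Theorem A: upper bound

Let $E''$ be the upper Γ-limit, with or without the boundary constraint. It is lower semicontinuous in $L^1\times L^1$.

### 5.1 Lipschitz displacements

Let $u$ be Lipschitz, with $u=u_0$ on $\partial\Omega$ in the constrained case. We show that
$$E''(u,0)\le\int_\Omega W(e(u))\,dx.\tag{5.1}$$
The construction superposes families of thin layers, extending the examples in [BIR1, Section 3.1].

Fix $\delta>0$. Approximate $e(u)$ in $L^\infty$ by a simple function. Decompose each of its finitely many values almost optimally, using the definition of $W$ and (4.2). Write the small remainder as a combination of the matrices $\pm\mathbf e_k\odot\mathbf e_l$ with small nonnegative measurable coefficients.

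This produces finitely many matrices $\xi_i=a_i\odot b_i$ with $|b_i|=1$, a number $M\ge1$, measurable functions $\theta_i:\Omega\to[0,M]$, and a simple function $\zeta$, such that
$$e(u)=\zeta+\sum_{i=1}^N\theta_i\xi_i,\qquad\int_\Omega f_\beta(\zeta)+\sum_{i=1}^N\theta_ig(\xi_i)\,dx\le\int_\Omega W(e(u))\,dx+\delta .\tag{5.2}$$
If $\beta=\infty$, then $\zeta=0$. Thus $\beta_\varepsilon\int f(\zeta)\to\int f_\beta(\zeta)$ in all cases. Constants below may depend on these choices, but not on $\varepsilon$.

For $\varepsilon<1/M$, choose $\theta_i^\varepsilon\in C_c^\infty(\Omega;[0,M])$ with $\|\theta_i^\varepsilon-\theta_i\|_1\le\varepsilon/(1+\beta_\varepsilon)$. Let $\langle t\rangle$ be the fractional part of $t$, and define
$$S(\vartheta,t)=\min(\langle t\rangle,\vartheta)-\vartheta\langle t\rangle\qquad(0\le\vartheta\le1).$$
This function is Lipschitz and $0\le S\le\vartheta$. Away from $\langle t\rangle\in\{0,\vartheta\}$ it is smooth, with
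$$|\partial_\vartheta S|\le1,\qquad\partial_tS=\mathbf 1_{\{\langle t\rangle<\vartheta\}}-\vartheta.$$

For periods $h_i>0$ set
$$u_\varepsilon(x)=u(x)+\sum_{i=1}^N\frac{h_i}\varepsilon\,S\Big(\varepsilon\theta_i^\varepsilon(x),\frac{x\cdot b_i}{h_i}\Big)a_i,$$
$$\chi^i(x)=\mathbf 1_{\{\langle x\cdot b_i/h_i\rangle<\varepsilon\theta_i^\varepsilon(x)\}},\qquad\chi_\varepsilon=\max_i\chi^i .$$
At fixed $\varepsilon$, we have $\chi^i\overset*\rightharpoonup\varepsilon\theta_i^\varepsilon$ in $L^\infty$ as $h_i\to0$. We can therefore choose $h_1,\dots,h_N$ successively so small that
$$h_i(1+\|\nabla\theta_i^\varepsilon\|_\infty)\le\frac\varepsilon{1+\beta_\varepsilon},\qquad\int\chi^i\le\varepsilon\int\theta_i^\varepsilon+\varepsilon^2,\qquad\int\chi^i\chi^l\le C\varepsilon^2\quad(l<i).$$
Then $u_\varepsilon$ is Lipschitz, equals $u$ near $\partial\Omega$, and converges uniformly to $u$. Also $\chi_\varepsilon\to0$ in $L^1$.

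Both $x\cdot b_i/h_i$ and $x\cdot b_i/h_i-\varepsilon\theta_i^\varepsilon(x)$ are strictly increasing in the direction $b_i$. They take integer values only on a null set, so the chain rule applies almost everywhere. It gives
$$e(u_\varepsilon)=\zeta_\varepsilon+\frac1\varepsilon\sum_i\chi^i\xi_i,\qquad\zeta_\varepsilon=\zeta+\sum_i(\theta_i-\theta_i^\varepsilon)\xi_i+\sum_ih_i\,\partial_\vartheta S\;a_i\odot\nabla\theta_i^\varepsilon .$$
Here $\|\zeta_\varepsilon\|_\infty\le C$ and $\beta_\varepsilon\|\zeta_\varepsilon-\zeta\|_1\le C\varepsilon$. In particular, $\varepsilon e(u_\varepsilon)$ is uniformly bounded.

Split $\Omega$ according to whether none, exactly one, or at least two of the $\chi^i$ equal $1$. Since $f$ and $g$ are nonnegative and locally Lipschitz,
$$\begin{aligned}E_\varepsilon(u_\varepsilon,\chi_\varepsilon)&\le\beta_\varepsilon\int f(\zeta_\varepsilon)+\frac1\varepsilon\sum_i\int\chi^ig(\xi_i+\varepsilon\zeta_\varepsilon)+\frac C\varepsilon\sum_{l<i}\int\chi^i\chi^l\\&\le\beta_\varepsilon\int f(\zeta)+\sum_ig(\xi_i)\int\theta_i+C\varepsilon .\end{aligned}$$
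Let $\varepsilon\to0$, use (5.2), and then let $\delta\to0$. This proves (5.1).

### 5.2 General displacements

Since $\Omega$ is Lipschitz, there are finitely many nonnegative $\varphi_i\in C_c^\infty(\mathbb R^n)$ with $\sum_i\varphi_i=1$ near $\overline\Omega$, and probability densities $\varrho_i\in C_c^\infty(\mathbb R^n)$, such that the following holds for all small $r>0$:

> If $x\in\overline\Omega$, $y\in\operatorname{supp}\varrho_i$, and one of the points $x$, $x+ry$ lies in $\operatorname{supp}\varphi_i$, then $x+ry\in\Omega$.

In a boundary chart, it suffices to take $\varrho_i$ supported in an open cone of inward directions.

Put $\varrho_{i,r}^\pm(y)=r^{-n}\varrho_i(\pm y/r)$. For $v\in BD(\mathbb R^n)$ vanishing outside $\Omega$, define the smooth functions
$$v_r^\pm=\sum_i\varrho_{i,r}^\pm*(\varphi_iv).$$
They converge to $v$ in $L^1$ as $r\to0$, and $v_r^+$ has compact support in $\Omega$. Moreover,
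$$e(v_r^\pm)=\sum_i\varrho_{i,r}^\pm*\big(\varphi_ie(v)+v\odot\nabla\varphi_i\big)+p_r^\pm,\qquad p_r^\pm=\sum_i\varrho_{i,r}^\pm*(\varphi_iE^sv).$$
The first sum converges to $e(v)$ in $L^1$, because $\sum_i\nabla\varphi_i=0$ on $\Omega$. Since $H$ is sublinear and nonnegative,
$$\int_\Omega H(p_r^+)\,dx\le\int_{\overline\Omega}H(E^sv),\qquad\int_\Omega H(p_r^-)\,dx\le\int_\Omega H(E^sv).$$
The second bound uses that the values of $p_r^-$ in $\Omega$ depend only on $E^sv|_\Omega$.

Now let $u\in BD(\Omega)$. For part 1, take $v=u\mathbf 1_\Omega$ and $u_r=v_r^-$. By Lemma 4.1,
$$\limsup_{r\to0}\int_\Omega W(e(u_r))\,dx\le E_0(u,0).$$
For part 2, take $v=(u-u_0)\mathbf 1_\Omega$ and $u_r=u_0+v_r^+$. By Lemma 4.1 and (4.1), the same bound holds with $\int_{\partial\Omega}H((u_0-u)\odot\nu)\,d\mathcal H^{n-1}$ added on the right.

In both cases $u_r\to u$ in $L^1(\Omega)$, and (5.1) applies to $u_r$. Lower semicontinuity of $E''$ gives the upper bound. Theorem A is proved. ∎

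## 6. The yield sets

When $|a|=|b|$, the vectors $a+b$ and $a-b$ are orthogonal, and
$$4\,a\odot b=(a+b)\otimes(a+b)-(a-b)\otimes(a-b).$$
Hence $\Lambda$ consists exactly of the matrices
$$P\,v\otimes v-N\,v'\otimes v',\qquad P,N\ge0,\quad v,v'\text{ orthonormal}.\tag{6.1}$$

*Proof of Corollary 1.1.* Take $X=H^1$, $f(\xi)=\frac12\mathbf A_s\xi:\xi$ and $g(\xi)=\kappa+\frac\alpha2\mathbf A_w\xi:\xi$. The condition $\tau\in K$ reads
$$\tau b\cdot a-\tfrac\alpha2\mathsf A(b)a\cdot a\le\kappa\qquad\text{for all }a\in\mathbb R^n,\ |b|=1.$$
Maximizing in $a$ gives $K=K_\alpha$.

In case 1, take $\beta_\varepsilon=1$. Then $(1-o(1))E_\varepsilon\le F_\varepsilon\le(1+o(1))E_\varepsilon$ uniformly, so the Γ-limits agree.

In case 2, take $\alpha=1$ in the definition of $g$. Then $\sqrt{\varepsilon/\eta_\varepsilon}\,F_\varepsilon$ is exactly $E_{\varepsilon'}$, with $\varepsilon'=\sqrt{\varepsilon\eta_\varepsilon}\to0$ and stiffness factor $\sqrt{\varepsilon/\eta_\varepsilon}\to\infty$. For $\beta=\infty$ we have $W=H$.

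For assertion 3, note that $\inf_{\theta>0}\theta g(\xi/\theta)=\sqrt{2\alpha\kappa\,\mathbf A_w\xi:\xi}$. By (4.2), $H_\alpha$ is the largest sublinear function that lies below this quantity on $\Lambda$. On the matrices (6.1),
$$h(\xi)=\mu_w(P+N)^2+(\lambda_w+\mu_w)(P-N)^2=\mathbf A_w\xi:\xi .$$
Since $\sqrt h$ is a norm, $H_\alpha\ge\sqrt{2\alpha\kappa h}$.

Conversely, given $\xi\in\mathbb M$, let $P$ and $-N$ be the sums of its positive and of its negative eigenvalues. Then $\xi$ is a convex combination of matrices (6.1) built from its eigenvectors with these same $P$ and $N$. On each of them $h$ takes the value $h(\xi)$. Therefore $H_\alpha(\xi)\le\sqrt{2\alpha\kappa h(\xi)}$. ∎

Finally, we describe exactly which plasticity models arise in Theorem A.

**Proposition 6.1.** *A set $K\subset\mathbb M$ has the form (1.2) for some $g$ satisfying (G) if and only if it is a compact neighbourhood of $0$ and an intersection of half-spaces $\{\tau:\tau b\cdot a\le c\}$. If $g$ is isotropic, membership in $K$ depends only on the largest and smallest eigenvalues of $\tau$.*

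*Proof.* Necessity follows from (1.2) and Lemma 4.1.

For sufficiency, let $H$ be the support function of the given set $K$, and put $g=\frac12(1+H^2)$. This function satisfies (G), and $\inf_{\theta>0}\theta g(\xi/\theta)=H(\xi)$. So the set (1.2) is $\{\tau:\tau:\xi\le H(\xi)\text{ for all }\xi\in\Lambda\}$, which equals $K$ by hypothesis.

If $g$ is isotropic, its value on (6.1) is a function $\bar g(P,N)$. Maximizing $\tau:\xi$ over $v,v'$ gives
$$K=\{\tau:\ P\tau_{\max}-N\tau_{\min}\le\bar g(P,N)\text{ for all }P,N\ge0\}.\qquad∎$$

For example, consider a damaged phase that responds differently to tension and compression:
$$g(\xi)=\kappa+\tfrac1p|\xi^+|^p+\tfrac1q|\xi^-|^q,\qquad1<p,q<\infty,$$
where $\xi^\pm$ are the positive and negative parts of $\xi$. With $p',q'$ the conjugate exponents, the limit yield criterion in every dimension is
$$\tfrac1{p'}(\tau_{\max})_+^{p'}+\tfrac1{q'}(-\tau_{\min})_+^{q'}\le\kappa .$$

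## References

[AA] A. Arroyo-Rabasa, A. Aussedat, *Quantified rigidity of $\mathcal A$-free Young measure concentrations*, arXiv:2606.16762.

[AIR] D. Andreakis, F. Iurlano, F. Rindler, *Shape optimization of light structures with general Hooke's laws*, arXiv:2609.08732.

[Ba] J.-F. Babadjian, *Traces of functions of bounded deformation*, Indiana Univ. Math. J. 64 (2015), 1271–1290.

[BIR1] J.-F. Babadjian, F. Iurlano, F. Rindler, *Concentration versus oscillation effects in brittle damage*, Comm. Pure Appl. Math. 74 (2021), 1803–1854; arXiv:1906.02019.

[BIR2] J.-F. Babadjian, F. Iurlano, F. Rindler, *Shape optimization of light structures and the vanishing mass conjecture*, Duke Math. J. 172 (2023), 43–103.

[Bo1] É. Bonhomme, *Perfect plasticity versus damage: an unstable interaction between irreversibility and Γ-convergence through variational evolutions*, ESAIM Control Optim. Calc. Var. 30 (2024), 34.

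[Bo2] É. Bonhomme, *Effects of oscillation scales in discrete brittle damage models*, arXiv:2502.08330.

[Bou] G. Bouchitté, *Optimization of light structures: the vanishing mass conjecture*, arXiv:2001.02022.

[DGPR] G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, *Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael–Simon inequality*, arXiv:2609.34573.

[DPR] G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016), 1017–1039.

[FM] G. A. Francfort, J.-J. Marigo, *Stable damage evolution in a brittle continuous medium*, Eur. J. Mech. A Solids 12 (1993), 149–189.

[FT] B. Firester, R. Tsiamis, *The anisotropic Michael–Simon inequality*, arXiv:2608.31164.

[GR] L. Gennaioli, F. Rindler, *Concentration phenomena and the Vanishing Mass Conjecture*, arXiv:2608.20899.

[O] D. Ornstein, *A non-inequality for differential operators in the $L_1$ norm*, Arch. Rational Mech. Anal. 11 (1962), 40–49.

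[S] S. Scalabrino, *Geometric rigidity principles for $\mathscr A$-free Young measures*, arXiv:2610.22560.

[T] R. Temam, *Mathematical Problems in Plasticity*, Gauthier-Villars, 1985.
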